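\documentclass[11pt,leqno,oneside]{amsbook}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{chapter}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{zygmund}[equation]{Zygmund Conjecture in $\mathbb R^n$}
\newtheorem{packing}[equation]{Packing Lemma}
\newtheorem{decoupling}[equation]{Cone Decoupling Theorem}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathcal P}
\newcommand{\MS}{\operatorname{M}_{\mathrm S}}
\newcommand{\ind}{\mathbf 1}
\DeclareMathOperator*{\avg}{avg}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\frontmatter
\title[Zygmund Conjecture on the Heisenberg Group]
{On the Conjecture of Zygmund for Horizontal Vector Fields on the Heisenberg Group}
\author{Claude}
\date{Autonomous unpublished manuscript}

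\begin{abstract}
Let $v$ be a Lipschitz map from the Heisenberg group $\mathbb H=\R^3$ to the unit circle. It
selects a horizontal line through each point. We prove that the maximal function
\[
\operatorname M_{v,\epsilon}f(p):=\sup_{0<r\le\epsilon}\frac1{2r}\int_{-r}^r|f(p\cdot(sv(p),0))|\,ds
\]
maps $L^2$ to weak $L^2$, where $\epsilon$ depends only on the Lipschitz constant. This is
Zygmund's conjecture for $\mathbb H$, and it contains the recently proved planar conjecture.
Horizontal lines are straight, so we also obtain Zygmund's differentiation conjecture in
Euclidean $\R^3$ for every Lipschitz vector field whose lines belong to a linear line complex.
The proof combines a packing argument with decoupling estimates for Lipschitz surfaces in the
space of lines.
\end{abstract}

\maketitle
\tableofcontents

\chapter*{Preface}

Zygmund asked whether a square integrable function can be recovered from its averages over short
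segments, when the direction of the segment is a Lipschitz function of its center. Lacey and Li
\cite{LL} studied this question together with Stein's companion question for the Hilbert
transform. In the plane both now have positive answers \cite{Long,OAI}. For lines in three
dimensions both are open.

The geometric arguments in the plane use that the segments crossing a given segment fill out a
neighborhood of it. Overlap of segments is then detected by a classical maximal function. In three
dimensions the crossing segments only sweep out surfaces, and this mechanism is lost.

We show how to replace it for the horizontal lines of the Heisenberg group. The horizontal lines
through a point lie in a plane, but these planes form a contact structure, so the problem cannot
be sliced into planar ones. The twisting of the planes curves the surfaces just mentioned, and
therefore averaging over them is smoothing. The difficulty is to use this smoothing with no loss
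in the number of lengths or the number of angles, and with one derivative of the vector field.

Chapter 1 states the results. Chapter 2 turns them into a question about tangent parabolas.
Chapters 3 and 4 contain the proof.

\mainmatter

\chapter{Overview of Principal Results}

The question behind this work is the following. Its planar form is \cite[Conjecture 1.2]{LL}.

\begin{zygmund}
If $v:\R^n\to S^{n-1}$ is Lipschitz and $f\in L^2_{\mathrm{loc}}(\R^n)$, then
\begin{equation}\label{e.diff}
\lim_{r\to0}\frac1{2r}\int_{-r}^rf(p+sv(p))\,ds=f(p)\qquad\text{a.e.}
\end{equation}
Moreover the associated maximal function, truncated at a length determined by the Lipschitz
constant, is of weak type $(2,2)$.
\end{zygmund}

The Heisenberg group $\mathbb H$ is $\R^3$ with Lebesgue measure and the product
\[
(x,y,t)\cdot(x',y',t')=\bigl(x+x',\,y+y',\,t+t'+\tfrac12(xy'-yx')\bigr).
\]
We give it the left invariant Riemannian metric which is Euclidean at the origin. A map
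$v=(v_1,v_2):\mathbb H\to S^1$ assigns to $p=(x,y,t)$ the \emph{horizontal line}
\begin{equation}\label{e.line}
p\cdot(sv(p),0)=p+s\bigl(v_1(p),\,v_2(p),\,\tfrac12(xv_2(p)-yv_1(p))\bigr),\qquad s\in\R.
\end{equation}
For Borel functions $f$ set
\[
\operatorname M_{v,\epsilon}f(p):=\sup_{0<r\le\epsilon}\frac1{2r}\int_{-r}^r|f(p\cdot(sv(p),0))|\,ds.
\]
Our principal result is that Zygmund's conjecture holds on $\mathbb H$.

\begin{theorem}\label{t.main}
There is an absolute constant $K$ with the following property. If $\Lambda\ge1$, the map
$v:\mathbb H\to S^1$ is $\Lambda$-Lipschitz, and $\epsilon=(K\Lambda)^{-1}$, then
\[
\sup_{\alpha>0}\alpha\,|\{\operatorname M_{v,\epsilon}f>\alpha\}|^{1/2}\le K\|f\|_2.
\]
Consequently $\operatorname M_{v,\epsilon}$ is bounded on $L^p$ for $2<p\le\infty$, and the
averages of any $f\in L^2_{\mathrm{loc}}$ converge to $f$ almost everywhere.
\end{theorem}

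No curvature or nondegeneracy condition is placed on $v$. Fields and functions that do not depend
on $t$ give the planar conjecture. In particular the planar counterexamples recalled in \cite{LL}
show that H\"older continuity of an index less than one would not suffice.

There is a purely Euclidean consequence. A \emph{linear line complex} is the family of lines in
$\R^3$ orthogonal to a nonzero Killing field $\Xi(p)=A+B\times p$.

\begin{corollary}\label{c.euclid}
Let $v:\R^3\to S^2$ be Lipschitz and satisfy $v\cdot\Xi=0$ for a nonzero Killing field $\Xi$. Then
\eqref{e.diff} holds for all $f\in L^2_{\mathrm{loc}}(\R^3)$.
\end{corollary}

For translations and rotations the lines lie in a pencil of planes, and the statement is planar.
The new case is the general one, a screw motion. We do not settle the conjecture for arbitrary
Lipschitz fields in $\R^3$, and we prove nothing about the Hilbert transform or about $p<2$.

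\bigskip

Here is the plan of the proof. By duality we must bound the total weight of the shorter segments
that cross a fixed segment. The base points of the shorter segments are sorted into parallel
planes, called slices. All crossing segments from one slice make about the same angle with the
fixed segment. If this angle is common among nearby slices, we apply a stopping time argument along
the fixed segment. If it is rare, we show that it belongs to a short list of angles which the
shorter segment determines by itself. In both cases the main term is controlled by the strong
maximal function. The remainder is a convolution with the light cone in the space of lines. It is
estimated in $L^6$, uniformly in the direction of the fixed segment. In the first case the estimate
has to be summed over angles, and in the second over lengths. These are Lemmas~\ref{l.angles}
and~\ref{l.lengths}.

\bigskip

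We turn to earlier work. Real analytic fields were treated by Bourgain \cite{B89} in the plane and
by Stein and Street \cite{SS} in all dimensions. Smooth fields of finite type fall under the theory
of Christ, Nagel, Stein and Wainger \cite{CNSW}. For Lipschitz fields in the plane, Lacey and Li
\cite{LL} proved a weak $L^2$ bound for rectangles in which the field is dense, by a covering
argument descending from C\'ordoba and Fefferman \cite{CF} and Str\"omberg \cite{St}. Stein's planar
conjecture was proved in \cite{OAI}. Long \cite{Long} proved Zygmund's planar conjecture, in strong
$L^2$ form, and its analog for hyperplanes. Li and Zhang \cite{LZ} treat $m$-dimensional disks in
$\R^{m+d}$ under geometric hypotheses which require $m\ge d$, so lines in $\R^3$ are excluded. For
Lipschitz fields in any codimension, De Pauw \cite{DP} proved a lower bound for upper densities.
The horizontal lines are also known as $SL_2$ lines, and the Kakeya problem for them was solved by
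F\"assler and Orponen \cite{FO} and by Katz, Wu and Zahl \cite{KWZ}.

Several ideas below come from these and other sources. Ordering two segments by length and fixing
the longer one is common to \cite{LL,Long,LZ}. The use of one test at the centers of the shorter
segments and another along the longer one appears in \cite{Long}. A dyadic partition of the longer
segment at each fixed angle appears in \cite{LZ}. The operator attached to one slice is a rough
relative of the circular maximal function of Bourgain \cite{B86} and of the maximal functions of
Marletta and Ricci \cite{MR}. Estimating such operators by decoupling is an idea of Wolff \cite{W}.
The proof quotes only the decoupling theorem of Bourgain and Demeter \cite{BD} and classical maximal
and Littlewood--Paley inequalities.

\chapter[Connections]{Connections to Parabolas and to the Euclidean Conjecture}

We write $X\lesssim Y$ for $X\le CY$ with $C$ absolute, or depending only on an $\varepsilon>0$
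that appears in the inequality. The Lebesgue average over $I$ is written $\avg_I$.

\section*{Lines as Parabolas}

In the coordinates $(x,y,z)$, where $z=\frac12xy-t$, horizontal curves satisfy $dz=y\,dx$. A
horizontal line of slope $u=dy/dx$ is thus the curve $x\mapsto(x,j_xP)$, where
\[
j_xP:=(P'(x),P(x))
\]
and $P$ is a polynomial with $P''=u$. Two lines meet exactly when their polynomials are tangent.

Let $\PP$ be the space of real polynomials of degree at most two. For each $x$ the map
$P\mapsto(P'',j_xP)$ identifies $\PP$ with $\R^3$, and the resulting Lebesgue measure on $\PP$ does
not depend on $x$.

We write points of $\R^3$ as $b=(c,q)$, with $q=(y,z)$, and call $\{c\}\times\R^2$ the
\emph{slice} $c$. Let $u:\R^3\to[-1,1]$ be a Borel function with
\begin{equation}\label{e.lip}
|u(c,q)-u(c,q')|\le|q-q'|.
\end{equation}
No regularity in $c$ is assumed. For $b=(c,q)$ define $P_b\in\PP$ by $j_cP_b=q$ and $P_b''=u(b)$.

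\begin{theorem}\label{t.model}
Under \eqref{e.lip}, the operator
\[
f\longmapsto\sup_{0<r\le2^{-30}}\ \avg_{|x-c|<r}|f(x,j_xP_b)|,\qquad b=(c,q),
\]
is of weak type $(2,2)$ on $\R^3$, with an absolute constant.
\end{theorem}

\section*{Deduction of the Principal Results}

\begin{proof}[Proof of Theorem~\ref{t.main}]
The automorphism $(x,y,t)\mapsto(x/\Lambda,y/\Lambda,t/\Lambda^2)$ is $\Lambda^{-1}$-Lipschitz, so we
may assume $\Lambda=1$. Cover $\mathbb H$ by unit balls whose doubles have bounded overlap. By left
translation, it is enough to estimate $\operatorname M_{v,\epsilon}f$ on the unit ball at the origin.
Split this ball into four Borel sets, on each of which $v_1\ge|v_2|$ after a rotation about the $t$
axis.

On such a set $u=v_2/v_1$ is $C$-Lipschitz in the coordinates $(x,y,z)$, with $C\ge1$ absolute.
Extend it to a $C$-Lipschitz function $\R^3\to[-1,1]$. The dilation
$(x,y,z)\mapsto(Cx,Cy,C^2z)$ preserves horizontal lines and their slopes, and produces
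\eqref{e.lip}. Theorem~\ref{t.model} now gives the weak type bound. The remaining claims follow from
interpolation and the density of continuous functions.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.euclid}]
Suppose $A\cdot B\ne0$. A similarity of $\R^3$, possibly reversing orientation, takes $\Xi$ to a
multiple of $(y/2,-x/2,1)$. Then $(v_1,v_2)$ never vanishes, and the lines of $v$ are the lines
\eqref{e.line} of the locally Lipschitz map $(v_1,v_2)/|(v_1,v_2)|$. The preceding proof is local,
so \eqref{e.diff} follows.

If $A\cdot B=0$, then $\Xi$ is a translation or a rotation. So $v$ is tangent to a family of
parallel planes, or to the planes through an axis. Apply the planar theorem in each plane, and use
Fubini's theorem. The planar theorem follows from Theorem~\ref{t.model} by taking $u$ independent of
$z$, applying it to $f(x,y)\ind_{|z|<R}$, and letting $R\to\infty$.
\end{proof}

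\chapter[Overlap of Segments]{The Overlap of Horizontal Segments}

\section*{The Weak $L^2$ Estimate}

We prove Theorem~\ref{t.model}. Put $r_0=2^{-20}$. Every interval lies in an interval, at most six
times as long, from one of three shifted dyadic grids. We may therefore fix one grid, call its
members dyadic, and average over dyadic intervals $I\ni c$ with $r_1\le|I|\le r_0$. Our bounds will
not depend on $r_1>0$.

For $|x-c|\le10r_0$ the map
\[
\Phi_{c,x}(q):=j_xP_{(c,q)}
\]
differs from the identity by a $3|x-c|$-Lipschitz map. It is bi-Lipschitz, with Jacobian between
$\frac12$ and $2$. So for fixed $r_1$ the maximal operator is bounded on $L^2$, and it suffices to
treat continuous $f$. By mollification in $q$ we may then assume that $u(c,\cdot)$ is smooth for
each $c$.

\subsection*{The Dual Formulation}
Let $E\subset\R^3$ be a Borel set of finite measure. For each $b=(c,q)\in E$ choose, in a Borel
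manner, a dyadic interval $I(b)\ni c$ with $r_1\le|I(b)|\le r_0$. Put $E_I=\{b\in E:I(b)=I\}$, and
let $E_I^c\subset\R^2$ be its section in the slice $c$.

For a Borel function $g$ on $\R^2$ let
\[
w_{c,g}(x,\cdot):=(g/\det D\Phi_{c,x})\circ\Phi_{c,x}^{-1}.
\]
This is the density of the image of $g\,dq$ under $\Phi_{c,x}$. We identify sets with their
indicators. The \emph{overlap function} is
\[
W(x,q):=\sum_{I\ni x}\ \avg_{c\in I}\ w_{c,E_I^c}(x,q).
\]
For $f\ge0$ it satisfies
\begin{equation}\label{e.dual}
\int fW=\int_E\ \avg_{x\in I(b)}f(x,j_xP_b)\,db.
\end{equation}
Let $N$ be the least constant such that $\|W\|_2\le N|E|^{1/2}$ for all $E$ and all choices $I(b)$.
It is finite, since $\|W\|_1=|E|$ and $W\lesssim1+\log(r_0/r_1)$. Take for $E$ a subset of finite
measure of the set where the maximal function exceeds $\alpha$. Then \eqref{e.dual} gives
$\alpha|E|\le N\|f\|_2|E|^{1/2}$. So we must prove
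\begin{equation}\label{e.N}
N\lesssim1.
\end{equation}

\subsection*{The Exceptional Set}
The deviation of the field along the line of $b$ is
\[
a_b(x):=u(x,j_xP_b)-u(b).
\]
For $b\in E$ and $x\in I(b)$ define the \emph{rank}
\[
\rk_b(x):=\frac{|\{x'\in I(b):|a_b(x')|\le|a_b(x)|\}|}{|I(b)|}.
\]
The set where $\rk_b\le\delta$ has measure at most $\delta|I(b)|$. Define $W_\delta(x,\cdot)$ in the
same way as $W(x,\cdot)$, but using only those $b$ with $\rk_b(x)\le\delta$. Then $W_\delta\le W$ and
$\|W_\delta\|_1\le\delta|E|$. Hence
\[
\|W_\delta\|_{6/5}\le\|W_\delta\|_1^{2/3}\|W\|_2^{1/3}\le\delta^{2/3}N^{1/3}|E|^{5/6}.
\]
It follows that
\[
W^\sharp:=\sum_{\delta=1,\frac12,\frac14,\dots}\delta^{-1/2}W_\delta
\qquad\text{satisfies}\qquad\|W^\sharp\|_{6/5}\lesssim N^{1/3}|E|^{5/6}.
\]
Let $\MS$ be the strong maximal operator in $(y,z)$, acting in each slice. It is bounded on
$L^{6/5}$. For $A=CN^{1/3}$, with $C$ a large absolute constant, the set
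\begin{equation}\label{e.F}
F:=\{b\in E:\MS W^\sharp(b)\le A\}
\end{equation}
satisfies $|E\setminus F|\le|E|/4$. Define $F_I$ and $F_I^c$ as for $E$, and for dyadic $L$ put
\[
V_L(x,q):=\sum_{I:\ x\in I\subset L}\ \avg_{c\in I}\ w_{c,F_I^c}(x,q).
\]

\begin{packing}\label{l.pack}
There is a function $H\ge0$ with $\|H\|_2\lesssim|E|^{1/2}$ such that for almost every $b\in E$, with
$L=I(b)$ and $P=P_b$,
\[
\avg_{x\in L}V_L(x,j_xP)\lesssim1+A+\Bigl(\avg_{x\in L}H(x,j_xP)\Bigr)^{1/3}.
\]
\end{packing}

Let us deduce \eqref{e.N}. Write $W_F$ for the overlap function of $F$. Expand its square, and use
that two dyadic intervals which meet are nested. By \eqref{e.dual} and H\"older's inequality,
\begin{align*}
\|W_F\|_2^2&\le2\int_F\ \avg_{x\in I(b)}V_{I(b)}(x,j_xP_b)\,db\\
&\lesssim(1+A)|E|+|E|^{2/3}\Bigl(\int HW\Bigr)^{1/3}\lesssim(1+N^{1/3})|E|.
\end{align*}
The overlap function of $E\setminus F$ has norm at most $\frac12N|E|^{1/2}$. Thus
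$N\le C(1+N^{1/6})+\frac12N$, which proves \eqref{e.N}.

\section*{Definitions and Principal Lemmas}

The proof of the Packing Lemma needs four facts about the lines from one slice. Let
\[
\Theta:=\{\pm(1.01)^k:k\in\mathbb Z\}
\]
be our set of \emph{angles}. We say that the slice $c$ \emph{makes angle $\theta$ with} $P\in\PP$ if
\[
1\le\frac{u(c,j_cP)-P''}{\theta}<1.01.
\]
In this case we call $b=(c,q)$ \emph{near} if $|q-j_cP|\le|\theta|/100$, and \emph{far} otherwise.

\begin{lemma}\label{l.near}
Suppose that the slice $c$ makes angle $\theta$ with $P$. Put $a(x)=u(x,j_xP)-P''$. Let $b=(c,q)$ and
$|x-c|\le2r_0$.
\begin{enumerate}
\item If $j_xP_b=j_xP$, then $b$ is near.
\item If $b$ is near, then $|P_b''-P''-\theta|\le|\theta|/50$ and
\begin{equation}\label{e.near}
|a_b(x)-a(x)+\theta|\le|\theta|/25.
\end{equation}
\item If $b$ is far, then $|j_xP_b-j_xP|\ge\frac14|q-j_cP|$.
\end{enumerate}
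\end{lemma}

\begin{proof}
Let $q_0=j_cP$. Then $P_{(c,q_0)}-P=\frac12a(c)(\cdot-c)^2$, so
$|\Phi_{c,x}(q_0)-j_xP|\le5r_0|\theta|$. The map $\Phi_{c,x}$ changes distances by a factor between
$1-6r_0$ and $1+6r_0$. This gives (3), and (1) follows from (3). For near $b$ it gives
$|j_xP_b-j_xP|\le|\theta|/50$. Now (2) follows from \eqref{e.lip}, applied in the slices $c$ and $x$.
\end{proof}

Fix a slice $c$ and an integrable Borel function $g:\R^2\to[0,1]$. Let $\theta\in\Theta$, and let $J$
be a dyadic interval with $|J|\le r_0$ and $\dist(J,c)\le r_0$. In Chapter 4 we construct real
continuous functions
\[
T^{\theta,J}_\lambda g:\PP\to\R,\qquad\lambda\in\{0,1,2,4,8,\dots\},
\]
which depend measurably on $c$. They split the average of $w_{c,g}$ over a segment into frequencies.
Put
\[
\beta_{\theta,r}(y,z):=\frac1{\theta^2r^3}\Bigl(1+\frac{|y|}{|\theta|r}+\frac{|z|}{|\theta|r^2}\Bigr)^{-10},
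\]
so that $\beta_{\theta,r}*|f|\lesssim\MS f$. Call $P$ \emph{regular} for $(c,g)$ if, for almost every
$x$ with $|x-c|\le10r_0$, the origin is a Lebesgue point of $h\mapsto w_{c,g}(x,j_xP+(0,h))$.

\begin{lemma}\label{l.split}
If $\dist(x,J)\le2|J|$, then
\begin{equation}\label{e.low}
|T_0^{\theta,J}g(P)|\lesssim\int g(q)\,\beta_{\theta,|J|}\bigl(j_xP_{(c,q)}-j_xP\bigr)\,dq.
\end{equation}
If the slice $c$ makes angle $\theta$ with $P$, and $P$ is regular for $(c,g)$, then the series
below converges and
\begin{equation}\label{e.split}
\avg_{x\in J}w_{c,g}(x,j_xP)\le\sum_\lambda T_\lambda^{\theta,J}g(P).
\end{equation}
\end{lemma}

The next Lemma concerns one length and all angles.

\begin{lemma}\label{l.angles}
Fix a dyadic $r\le r_0$, and for $x\in J$ set
\[
e_J(x,q):=\sup_{\theta\in\Theta}\ \sup_{P:\,j_xP=q}\ \sum_{\lambda\ge1}|T_\lambda^{\theta,J}g(P)|.
\]
Then, summing over the $J$ as above with $|J|=r$,
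\[
\sum_J\int_J\int_{\R^2}e_J(x,q)^6\,dq\,dx\lesssim r\|g\|_1.
\]
\end{lemma}

The last concerns one angle and all lengths.

\begin{lemma}\label{l.lengths}
Fix $\theta\in\Theta$. Let $g_I\ge0$ be indexed by finitely many dyadic $I\ni c$ with $|I|\le r_0$, and
suppose $G=\sum_Ig_I\le1$. Then
\[
\int_{\R^2}\ \sup_{P:\,j_cP=q}\Bigl(\sum_\lambda\Bigl|\sum_IT_\lambda^{\theta,I}g_I(P)\Bigr|\Bigr)^6dq
\lesssim\|G\|_1.
\]
\end{lemma}

\section*{The Proof of the Packing Lemma}

Fix a point of $E$, with interval $L$ and polynomial $P$. From now on $b$ denotes base points of the
shorter segments.

We shall apply \eqref{e.split} to the sections of countably many Borel subsets of $\R^3$, none of which
depends on $P$. For each such set, the $(c,x,q)$ at which the Lebesgue point condition fails form a
null set. The maps $\Phi$ are bi-Lipschitz, so Fubini's theorem shows that for almost every point of
$E$, the polynomial $P$ is regular for almost all of these sections. We assume this.

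Put $a(x)=u(x,j_xP)-P''$ and
\[
\omega(c,I):=\avg_{x\in I}w_{c,F_I^c}(x,j_xP).
\]
The quantity to be estimated is
\begin{equation}\label{e.total}
\int_LV_L(x,j_xP)\,dx=\int_L\ \sum_{I:\ c\in I\subset L}\omega(c,I)\,dc.
\end{equation}
Only those $b\in F_I$ for which $P_b$ is tangent to $P$ at a point of $I$ contribute to $\omega(c,I)$.

If $a(c)=0$, then $P$ is itself the polynomial of $(c,j_cP)$. Hence
$\omega(c,I)\le2\cdot\ind_{F_I}(c,j_cP)$, and these slices contribute at most $2|L|$ to
\eqref{e.total}. The other slices are sorted by angle. Set
\begin{align*}
Z_\theta&:=\{c\in L:1\le a(c)/\theta<1.01\},\\
Z_\theta^*&:=\{c\in L:\tfrac12|\theta|\le|a(c)|\le2|\theta|\},\\
B_\theta&:=\{c\in L:|a(c)|\le2|\theta|\}.
\end{align*}
We only consider $\theta$ with $|Z_\theta|>0$. Let $\rho_\theta$ be the power of two with
\[
2\rho_\theta|L|\le|B_\theta|<4\rho_\theta|L|.
\]
The sets $B_\theta$ are nested, and the sets $Z_\theta^*\subset B_\theta$ have bounded overlap. So for
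each $\rho$,
\begin{equation}\label{e.level}
\sum_{\theta:\,\rho_\theta=\rho}|Z_\theta^*|\lesssim\rho|L|.
\end{equation}
For dyadic $I\subset L$ put
\[
d_\theta(I):=\max_{I\subset I'\subset L}\frac{|Z_\theta^*\cap I'|}{|I'|}.
\]
Call $I$ \emph{heavy} for $\theta$ if $d_\theta(I)\ge\rho_\theta$, and \emph{light} otherwise. Let
$\Omega_{\rm heavy}$ and $\Omega_{\rm light}$ be the parts of \eqref{e.total} in which $c\in Z_\theta$
and $I$ is heavy, respectively light, for $\theta$. We write $\operatorname M_L$ for the maximal
operator over dyadic subintervals of $L$, and $m_\theta:=\operatorname M_L\ind_{Z_\theta^*}$.

\subsection*{The Light Intervals}
We first attach lists of angles to each $b\in F$. They do not depend on $P$ or $L$.

Let $\rho\le1$ and $n\ge1$ be powers of two. Call $\theta'\in\Theta$ \emph{$\rho$-popular for $b$ in
$I'$} if
\[
\bigl|\{x\in I':\tfrac14\le-a_b(x)/\theta'\le4\}\bigr|\ge\rho|I'|.
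\]
For dyadic $L'\supset I(b)$ with $|L'|\le r_0$, let $\Theta_\rho(b,L')$ be the set of angles that are
$\rho$-popular for $b$ in some dyadic $I'$ with $I(b)\subset I'\subset L'$. These sets increase with
$L'$. Let $\Theta_{\rho,n}(b)$ be the largest of them having at most $n$ elements, or the empty set if
there is none.

Returning to $P$ and $L$, put
\begin{gather*}
Y_{\theta'}:=\{x\in L:\tfrac18|\theta'|\le|a(x)|\le8|\theta'|\},\\
\mathcal N_\rho(c):=\sharp\{\theta'\in\Theta:\operatorname M_L\ind_{Y_{\theta'}}(c)\ge\rho\}.
\end{gather*}
The sets $Y_{\theta'}$ have bounded overlap, so the weak $L^1$ inequality gives
\begin{equation}\label{e.count}
\int_L\mathcal N_\rho\lesssim|L|/\rho.
\end{equation}

\begin{lemma}\label{l.list}
Let $c\in Z_\theta$ and $\rho=\rho_\theta$, and let $I\ni c$ be light for $\theta$. If $b=(c,q)\in F_I$ is
near and $n\ge\mathcal N_\rho(c)+1000$, then $\theta\in\Theta_{\rho,n}(b)$.
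\end{lemma}

\begin{proof}
Since $I$ is light, $|Z_\theta^*|<\rho|L|$. So $|a|<|\theta|/2$ on a subset of $L$ of measure at least
$\rho|L|$. On this subset \eqref{e.near} gives $\frac14\le-a_b/\theta\le4$. Thus
$\theta\in\Theta_\rho(b,L)$. It remains to show that this set has at most $n$ elements.

Let $\theta'$ be $\rho$-popular for $b$ in $I'$, where $I\subset I'\subset L$, and let $S\subset I'$ be the
set in the definition of popularity. Suppose $|\theta'|\le|\theta|/10$. Then $S\subset Z_\theta^*$ by
\eqref{e.near}, which is impossible as $I$ is light. Suppose $|\theta'|\ge10|\theta|$. Then
$S\subset Y_{\theta'}$ by \eqref{e.near}, so $\theta'$ is counted by $\mathcal N_\rho(c)$. Fewer than
$1000$ angles remain.
\end{proof}

Apply Lemma~\ref{l.lengths} in the slice $c$, at the angle $\theta$, with $g_I$ the section of
$\{b\in F_I:\theta\in\Theta_{\rho,n}(b)\}$. Let $H_{\theta,\rho,n}(c,q)^6$ be the integrand in that
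Lemma, and put $H_{\rho,n}^6=\sum_\theta H_{\theta,\rho,n}^6$. These functions do not depend on $P$ or
$L$. Each list has at most $n$ elements, so
\begin{equation}\label{e.Hrn}
\|H_{\rho,n}\|_6^6\lesssim n|E|.
\end{equation}

Let $S_{\rho,n}$ be the set of $c\in L$ which lie in some $Z_\theta$ with $\rho_\theta=\rho$, and for which
$n$ is the least power of two not below $\mathcal N_\rho(c)+1000$. By \eqref{e.level} and
\eqref{e.count},
\[
|S_{\rho,n}|\lesssim\min\bigl(\rho,(\rho n)^{-1}\bigr)|L|.
\]
Let $c\in S_{\rho,n}$ and let $I$ be light. By Lemmas~\ref{l.near}(1) and~\ref{l.list}, replacing $F_I^c$
by $g_I$ does not change $\omega(c,I)$. We sum \eqref{e.split}, with $J=I$ and $g=g_I$, over all
$I\ni c$. All terms on the left are nonnegative, and so
\[
\sum_{I\ni c\ \text{light}}\omega(c,I)\le H_{\rho,n}(c,j_cP).
\]
Put $\gamma_{\rho,n}=\min(\rho,(\rho n)^{-1})^{2/3}n^{1/6}$. Splitting the sum in $n$ at $\rho^{-2}$
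shows that $\sum_n\gamma_{\rho,n}\lesssim\rho^{1/3}$. Hence $\sum_{\rho,n}\gamma_{\rho,n}\lesssim1$. Define
\[
H^{(1)}:=\sum_{\rho,n}\gamma_{\rho,n}\bigl(n^{-1/6}H_{\rho,n}\bigr)^3.
\]
Then $\|H^{(1)}\|_2\lesssim|E|^{1/2}$ by \eqref{e.Hrn}. H\"older's inequality, first on $S_{\rho,n}$ and
then in $(\rho,n)$, gives
\begin{equation}\label{e.light}
\Omega_{\rm light}\lesssim|L|\Bigl(\avg_{x\in L}H^{(1)}(x,j_xP)\Bigr)^{1/3}.
\end{equation}

\subsection*{The Heavy Intervals}
Let $\mathcal C_\theta$ be the set of heavy $I\subset L$ which have a \emph{witness}. This is a point
$b_*=(c_*,q_*)\in F_I$ with $c_*\in Z_\theta$, such that $P_{b_*}$ is tangent to $P$ at a point of $I$.
Heavy intervals without a witness contribute nothing.

Consider the dyadic intervals that lie in some member of $\mathcal C_\theta$ and strictly contain no
member of $\mathcal C_\theta$. Let $\mathcal J_\theta$ consist of the maximal ones. Each
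$I\in\mathcal C_\theta$ is the disjoint union of the $J\in\mathcal J_\theta$ it contains. Therefore
\begin{equation}\label{e.heavy}
\Omega_{\rm heavy}=\sum_\theta\sum_{J\in\mathcal J_\theta}|J|
\sum_{\substack{I\in\mathcal C_\theta\\ I\supset J}}\frac1{|I|}\int_{I\cap Z_\theta}
\avg_{x\in J}w_{c,F_I^c}(x,j_xP)\,dc.
\end{equation}
For $J\in\mathcal J_\theta$ and $x\in J$ we have
\begin{equation}\label{e.dJ}
\rho_\theta\le d_\theta(J)\le m_\theta(x).
\end{equation}
We apply \eqref{e.split} to the inner average in \eqref{e.heavy}, and treat $\lambda=0$ and
$\lambda\ge1$ separately.

\subsubsection*{The Term $\lambda=0$}
Fix $\theta$ and $J\in\mathcal J_\theta$, and put $r=|J|$. If $J\in\mathcal C_\theta$, set $I_*=J$.
Otherwise, by maximality, the parent of $J$ contains some $I_*\in\mathcal C_\theta$. In both cases
$I_*\subset I$ for every $I\in\mathcal C_\theta$ that contains $J$.

Let $b_*=(c_*,q_*)$ be a witness for $I_*$. By Lemma~\ref{l.near},
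$P_{b_*}-P=\frac12a_*(\cdot-s)^2$ with $|a_*|\le2|\theta|$ and $s\in I_*$. So the two coordinates of
$q_*-j_{c_*}P$ are $O(|\theta|r)$ and $O(|\theta|r^2)$. We use \eqref{e.low} with $x=c_*$, and split the
integral into its far and near points.

By Lemma~\ref{l.near}(3), the far points contribute to \eqref{e.low} at most a constant times
\[
\frac1{\theta^2r^3}\int_{|q|>|\theta|/100}\Bigl(\frac{|\theta|r}{|q|}\Bigr)^4dq\lesssim r\le|I|.
\]
Their total contribution to \eqref{e.heavy} is therefore
$\lesssim\sum_\theta\sum_{I\subset L}|I|\,|I\cap Z_\theta|\lesssim|L|$.

Now let $b=(c,q)\in F_I$ be near, where $c\in Z_\theta$ and $J\subset I\in\mathcal C_\theta$. Since
$c_*\in I\cap Z_\theta$, \eqref{e.near} gives $|a_b(c_*)|\le|\theta|/20$. By \eqref{e.near} again, every
$x\in I$ with $|a_b(x)|\le|\theta|/20$ lies in $Z_\theta^*$. Hence
\[
\rk_b(c_*)\le d_\theta(J).
\]
Let $\delta$ be the least power of two not below $d_\theta(J)$. We have shown that all the near points are
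counted in $W_\delta(c_*,\cdot)$. Replacing $j_{c_*}P$ by $q_*$ changes $\beta_{\theta,r}$ by a bounded
factor. So the near points contribute to the sum over $I$ in \eqref{e.heavy} at most a constant times
\[
\bigl(\beta_{\theta,r}*W_\delta(c_*,\cdot)\bigr)(q_*)\lesssim\delta^{1/2}\MS W^\sharp(b_*)
\lesssim A\,d_\theta(J)^{1/2}.
\]
The last step uses $b_*\in F$ and \eqref{e.F}. Finally, by \eqref{e.dJ}, the weak $L^1$ inequality and
\eqref{e.level},
\[
\sum_\theta\sum_{J\in\mathcal J_\theta}|J|\,d_\theta(J)^{1/2}
\le\sum_\theta\int_{\{m_\theta\ge\rho_\theta\}}m_\theta^{1/2}
\lesssim\sum_\theta\rho_\theta^{-1/2}|Z_\theta^*|\lesssim|L|.
\]
So the term $\lambda=0$ contributes $\lesssim(1+A)|L|$.

\subsubsection*{The Terms $\lambda\ge1$}
Let $c\in I$ and $k\ge0$. Apply Lemma~\ref{l.angles} with $g=F_I^c$ and $r=2^{-k}|I|$. Let $e_{c,I,k}$ be
the function on $I\times\R^2$ which equals $e_J$ over each $J\subset I$ of that length. Set
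\[
e_k(x,q)^6:=\sum_{I\ni x}\ \avg_{c\in I}\ e_{c,I,k}(x,q)^6,\qquad e:=\sum_{k\ge0}e_k.
\]
These functions do not depend on $P$ or $L$. Lemma~\ref{l.angles} gives
$\|e_k\|_6^6\lesssim2^{-k}|E|$, and so $H^{(2)}:=e^3$ satisfies $\|H^{(2)}\|_2\lesssim|E|^{1/2}$.

In \eqref{e.heavy}, write $|J|=\int_Jdx$, and sort the terms by $|I|/|J|=2^k$. For given $x$, $k$ and
$\theta$ there is at most one pair $J\subset I$ with $x\in J$. Call the larger interval $I_\theta$. If it
exists, then $m_\theta(x)\ge\rho_\theta$. The sets $Z_\theta$ are disjoint, so H\"older's inequality gives
\[
\sum_\theta\frac1{|I_\theta|}\int_{I_\theta\cap Z_\theta}e_{c,I_\theta,k}(x,j_xP)\,dc
\le\mathcal D(x)^{5/6}e_k(x,j_xP),
\]
where
\[
\mathcal D:=\sum_\theta m_\theta\ind_{\{m_\theta\ge\rho_\theta\}}
\le\sum_\rho\rho^{-1/2}\sum_{\theta:\,\rho_\theta=\rho}m_\theta^{3/2}.
\]
By the Fefferman--Stein inequality \cite{FS} on $L^{15/8}(\ell^{3/2})$ and \eqref{e.level}, the inner sum
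has $L^{5/4}(L)$ norm $\lesssim(\rho|L|)^{4/5}$. Hence $\int_L\mathcal D^{5/4}\lesssim|L|$. The terms
$\lambda\ge1$ therefore contribute at most
\[
\int_L\mathcal D(x)^{5/6}e(x,j_xP)\,dx\lesssim|L|\Bigl(\avg_{x\in L}H^{(2)}(x,j_xP)\Bigr)^{1/3}.
\]
Together with \eqref{e.light}, this proves the Packing Lemma with $H=H^{(1)}+H^{(2)}$. \qed

\chapter[Almost Orthogonality]{Almost Orthogonality Between Angles and Between Lengths}

It remains to prove Lemmas~\ref{l.split}, \ref{l.angles} and~\ref{l.lengths}. The slice is fixed, and
after a translation in $x$ we take $c=0$. We write $u(q)$ for $u(0,q)$. Let $\nu_g$ be the image of
$g\,dq$ under $q\mapsto P_{(0,q)}$. It is a measure on a Lipschitz surface in $\PP$.

\section*{The Cone of Tangencies}

Every $\Delta\in\PP$ with $\Delta''\ne0$ has a unique expression $\Delta=\frac12a(\cdot-s)^2+h$, and
$d\Delta=|a|\,da\,ds\,dh$. Tangency corresponds to the cone $h=0$. Fix smooth functions
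\[
\ind_{[3/4,3/2]}\le\psi\le\ind_{[1/2,2]},\qquad\ind_{[0,1]}\le\varphi\le\ind_{[-1,2]},\qquad
\ind_{[-1,1]}\le\chi\le\ind_{[-2,2]},
\]
with $\chi$ even. Let $\mu$ be the measure $\psi(a)\varphi(s)\,da\,ds$ on the cone.

A frequency $\xi=(\tau,\eta,\zeta)$ acts by $\langle\xi,\Delta\rangle=\tau\Delta''+\eta\Delta'(0)+\zeta\Delta(0)$.
For $\zeta\ne0$ put
\[
\vartheta:=\eta/\zeta,\qquad D:=\tau-\eta^2/(2\zeta).
\]
Then
\begin{equation}\label{e.phase}
\langle\xi,\tfrac12(\cdot-s)^2\rangle=D+\tfrac12\zeta(s-\vartheta)^2.
\end{equation}
Expand $\varphi$ in a Fourier integral and evaluate the Gaussian integral in $s$. For $\pm\zeta>0$ this
gives $\widehat\mu(\xi)=|\zeta|^{-1/2}\mathfrak m_\pm(D,\vartheta,1/\zeta)$, where, with constants $c_\pm$,
\[
\mathfrak m_\pm(D,\vartheta,t)=c_\pm\iint a^{-1/2}\psi(a)\,\widehat\varphi(\varrho)\,
e^{-iaD+i\varrho\vartheta+it\varrho^2/(2a)}\,d\varrho\,da.
\]
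These functions and all their $t$ derivatives are Schwartz in $(D,\vartheta)$, uniformly for $|t|\le2$.
At $t=0$ each $t$ derivative vanishes for $\vartheta\notin[-1,2]$. Consequently:
\begin{equation}\label{e.rapid}
\parbox{0.8\textwidth}{$\widehat\mu$ and all its derivatives decay rapidly in $\xi$ on the set where
$|\zeta|\ge\frac12$ and either $|\vartheta|\ge3$ or $|D|\ge|\zeta|$.}
\end{equation}

Put $X=\chi(\vartheta/3)\chi(D/\zeta)$. Define real kernels on $\PP$ by
\begin{align*}
\widehat K_\lambda&:=\widehat\mu\,X\,\bigl(\chi(\zeta/\lambda)-\chi(2\zeta/\lambda)\bigr),
\qquad\lambda=1,2,4,\dots,\\
\widehat K_0&:=\widehat\mu\,\chi(2\zeta)+\widehat\mu\,(1-X)\bigl(1-\chi(2\zeta)\bigr).
\end{align*}
For $J=[x_J,x_J+r)$ let $S\Delta(x)=\theta r^2\Delta((x-x_J)/r)$. This is a linear map of $\PP$ with
determinant $\theta^3r^3$. For a kernel $K$ set
\[
T_K^{\theta,J}g(P):=\frac1{\theta^2r^3}\int K\bigl(S^{-1}(Q-P)\bigr)\,d\nu_g(Q),
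\qquad T_\lambda^{\theta,J}:=T_{K_\lambda}^{\theta,J}.
\]
The Fourier transform of $T_K^{\theta,J}g$ is $|\theta|\,\widehat K(-S^*\xi)\,\widehat\nu_g(\xi)$. In the
coordinates $(D,\vartheta,\zeta)$,
\begin{equation}\label{e.adjoint}
S^*(D,\vartheta,\zeta)=\bigl(\theta D,\ (\vartheta-x_J)/r,\ \theta r^2\zeta\bigr).
\end{equation}

\begin{proof}[Proof of Lemma~\ref{l.split}]
Let $k_R$ have Fourier transform $\chi(\cdot/R)$. The function $\widehat\mu\,\chi(\zeta/R)$ is the Fourier
transform of the Schwartz function
\[
\mu_R(\Delta)=|a|^{-1}\psi(a)\varphi(s)k_R(h).
\]
With \eqref{e.rapid}, this shows that $K_0$ is Schwartz. If $\dist(x,J)\le2r$, then
\[
|S^{-1}\Delta|\gtrsim\frac{|\Delta'(x)|}{|\theta|r}+\frac{|\Delta(x)|}{|\theta|r^2},
\]
and \eqref{e.low} follows.

Next, $\sum_{\lambda\le R}K_\lambda-\mu_R$ has Fourier transform $\widehat\mu\,(1-X)(1-\chi(\zeta/R))$. By
\eqref{e.rapid} it tends to zero uniformly as $R\to\infty$. So we must find the limit of
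$T_{\mu_R}^{\theta,J}g(P)$.

Write $P_{(0,q)}-P=\frac12a(\cdot-x)^2+h$. Equivalently, $\Phi_{0,x}(q)=j_xP+(0,h)$. Differentiating gives
$D\Phi_{0,x}\,dq=(-a\,dx,\,dh)$, so the area element is $|a|\,dx\,dh/\det D\Phi_{0,x}$. Hence, with
$R'=R/(|\theta|r^2)$,
\[
T_{\mu_R}^{\theta,J}g(P)=\frac1r\iint w_{0,g}\bigl(x,j_xP+(0,h)\bigr)\,\psi\Bigl(\frac a\theta\Bigr)
\varphi\Bigl(\frac{x-x_J}r\Bigr)k_{R'}(h)\,dh\,dx.
\]
Here $a=a(x,h)$ is continuous and $w_{0,g}$ is bounded. As $P$ is regular, the limit is
\[
\frac1r\int w_{0,g}(x,j_xP)\,\psi\Bigl(\frac{a(x,0)}\theta\Bigr)\varphi\Bigl(\frac{x-x_J}r\Bigr)dx.
\]
By Lemma~\ref{l.near}, $\psi(a(x,0)/\theta)=1$ for $x\in J$. This proves \eqref{e.split}.
\end{proof}

\section*{A Trace Inequality}

Orthogonality between angles comes from the next Lemma. It is important that it holds for all
frequencies at once. The proof is an energy identity, and needs only one derivative of $u$.

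\begin{lemma}\label{l.trace}
For $|\kappa|\le\frac12$,
\[
\iint_{|\eta|\le|\zeta|/100}\Bigl|\widehat\nu_g\Bigl(\frac{\eta^2}{2\zeta}+\kappa\zeta,\eta,\zeta\Bigr)\Bigr|^2
d\eta\,d\zeta\lesssim\|g\|_2^2.
\]
\end{lemma}

\begin{proof}
We have $\widehat\nu_g(\xi)=\int g(q)e^{-i(\tau u(q)+\eta y+\zeta z)}\,dq$. The substitution
$(y,z)\mapsto(y,z+\kappa u(q))$ is $2$-bi-Lipschitz. It reduces us to $\kappa=0$, with $u$ now
$2$-Lipschitz.

Fix a bounded open set whose closure lies in $\{|\eta|<|\zeta|/100\}$. For smooth $f$ supported there, put
\[
U(a,y,z)=\iint f(\eta,\zeta)\,e^{i(a\eta^2/(2\zeta)+\eta y+\zeta z)}\,d\eta\,d\zeta.
\]
Let $B$ be the least constant with $\|U(u(q),q)\|_{L^2(dq)}\le B\|U(0,\cdot)\|_2$ for all such $f$. It is
finite by the Sobolev inequality in $a\in[-1,1]$. By duality and Plancherel's theorem, it suffices to
show $B\le2$.

Let $V$ be defined like $U$, with $(\eta/\zeta)f$ in place of $f$. Then $\partial_aU=\frac12\partial_yV$ and
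$\partial_yU=\partial_zV$. Therefore
\[
\partial_a|U|^2-\partial_y\Re(\overline UV)+\tfrac12\partial_z|V|^2=0.
\]
Apply the divergence theorem between the plane $a=0$ and the graph $a=u(q)$:
\[
\int\Bigl(|U|^2+u_y\Re(\overline UV)-\tfrac12u_z|V|^2\Bigr)(u(q),q)\,dq=\|U(0,\cdot)\|_2^2.
\]
The trace of $V$ on the graph has norm at most $\frac1{100}B\|U(0,\cdot)\|_2$. Hence
$B^2\le1+\frac2{100}B^2+\frac1{100^2}B^2$, and $B\le2$.
\end{proof}

\section*{The $L^6$ Estimate at One Length}

Let $\lambda\ge1$. We say that $K$ is of \emph{type $\lambda$} if
\[
\widehat K(\xi)=\lambda^{-1/2}\mathfrak m(D,\vartheta,\zeta/\lambda),
\]
where $\mathfrak m$ lies in a fixed bounded subset of the Schwartz class and is supported where
$|D|\le4\lambda$, $|\vartheta|\le6$ and $\frac12\le|\zeta/\lambda|\le2$. The kernel $K_\lambda$ is of type
$\lambda$.

Let $\Sigma=\lambda^{-1/2}\mathbb Z\cap[-7,7]$. The cone $D=0$ is a linear image of the light cone, so
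\cite[Theorem 1.2]{BD} reads as follows.

\begin{decoupling}\label{t.BD}
For $\sigma\in\Sigma$ let $f_\sigma$ have Fourier support where $|D|\le1$,
$|\vartheta-\sigma|\le\lambda^{-1/2}$ and $\lambda/2\le|\zeta|\le2\lambda$. Then for every $\varepsilon>0$,
\[
\Bigl\|\sum_\sigma f_\sigma\Bigr\|_6\lesssim\lambda^\varepsilon\Bigl(\sum_\sigma\|f_\sigma\|_6^2\Bigr)^{1/2}.
\]
\end{decoupling}

The inequality is preserved by invertible affine maps of the frequency space.

\begin{lemma}\label{l.six}
Let $K$ be of type $\lambda$, and let $0\le g\le1$ and $r\le r_0$. Then
\[
\sum_{\theta\in\Theta}\ \sum_{\substack{|J|=r\\ \dist(J,0)\le r_0}}
\frac1{|\theta|}\|T_K^{\theta,J}g\|_{L^6(\PP)}^6\lesssim\lambda^{-2+\varepsilon}\|g\|_1.
\]
\end{lemma}

\begin{proof}
Use smooth partitions of unity to write $K=\sum_{l\in\mathbb Z}\sum_{\sigma\in\Sigma}K_{l,\sigma}$, where
$\widehat K_{l,\sigma}$ is supported in $|D-l|\le1$ and $|\vartheta-\sigma|\le\lambda^{-1/2}$. Let
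$f_{l,\sigma}^{\theta,J}$ be the corresponding piece of $T_K^{\theta,J}g$, and put
$\langle l\rangle=1+|l|$.

\emph{The $L^\infty$ bound.} Let $(\tau_\sigma,\eta_\sigma,\zeta)$ be the coordinates dual to
$(\Delta'',\Delta'(\sigma),\Delta(\sigma))$. Then $D=\tau_\sigma-\eta_\sigma^2/(2\zeta)$ and
$\vartheta=\sigma+\eta_\sigma/\zeta$. As a function of
$(\tau_\sigma-l,\lambda^{-1/2}\eta_\sigma,\lambda^{-1}\zeta)$, the multiplier $\widehat K_{l,\sigma}$ has
bounded support, and its derivatives are $O(\langle l\rangle^{-10}\lambda^{-1/2})$. Hence
$|K_{l,\sigma}|\lesssim\langle l\rangle^{-10}K_\sigma^+$, where
\begin{equation}\label{e.plank}
K_\sigma^+(\Delta):=\lambda\bigl(1+|\Delta''|+\lambda^{1/2}|\Delta'(\sigma)|+\lambda|\Delta(\sigma)|\bigr)^{-20}.
\end{equation}
For $x=x_J+r\sigma$, the image of $\nu_g$ under $j_x$ has density $w_{0,g}(x,\cdot)\le2$. Discarding the
term $|\Delta''|$ in \eqref{e.plank} and integrating, we obtain
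\begin{equation}\label{e.infty}
T_{K_\sigma^+}^{\theta,J}g\lesssim\lambda^{-1/2},\qquad\text{and so}\qquad
\|f_{l,\sigma}^{\theta,J}\|_\infty\lesssim\langle l\rangle^{-10}\lambda^{-1/2}.
\end{equation}

\emph{The $L^2$ bound.} Put $\kappa=D/\zeta$. By \eqref{e.adjoint}, on the Fourier support of
$f_{l,\sigma}^{\theta,J}$ we have
\[
|\theta|\simeq\frac\lambda{r^2|\zeta|},\qquad|\vartheta-x_J-r\sigma|\le r\lambda^{-1/2},\qquad
|\kappa|\le\kappa_l:=\min\Bigl(\frac{2\langle l\rangle r^2}\lambda,\,8r^2\Bigr).
\]
In particular $|\vartheta|\le\frac1{100}$. For fixed $l$, a frequency belongs to the support for only
$O(1)$ triples $(\theta,J,\sigma)$. The point is that the bound $\kappa_l$ does not depend on $\theta$. Since
$d\xi=|\zeta|\,d\kappa\,d\eta\,d\zeta$, Plancherel's theorem and Lemma~\ref{l.trace} give
\begin{align*}
\sum_{\theta,J,\sigma}\frac1{|\theta|}\|f_{l,\sigma}^{\theta,J}\|_2^2
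&\lesssim\frac{\langle l\rangle^{-20}}\lambda\int_{|\vartheta|\le\frac1{100},\ |\kappa|\le\kappa_l}
\frac\lambda{r^2|\zeta|}\,|\widehat\nu_g(\xi)|^2\,d\xi\\
&\lesssim\langle l\rangle^{-20}\frac{\kappa_l}{r^2}\|g\|_2^2\lesssim\lambda^{-1}\|g\|_1.
\end{align*}

\emph{Conclusion.} Combining this with \eqref{e.infty},
\[
\sum_{\theta,J,\sigma}\frac1{|\theta|}\|f_{l,\sigma}^{\theta,J}\|_6^6
\lesssim\langle l\rangle^{-40}\lambda^{-3}\|g\|_1.
\]
For fixed $(l,\theta,J)$, the Fourier supports are an affine image of those in Theorem~\ref{t.BD}. As
$\sharp\Sigma\lesssim\lambda^{1/2}$, that theorem and H\"older's inequality give
\[
\Bigl\|\sum_\sigma f_{l,\sigma}^{\theta,J}\Bigr\|_6^6
\lesssim\lambda^{1+\varepsilon}\sum_\sigma\|f_{l,\sigma}^{\theta,J}\|_6^6.
\]
Sum over $\theta$ and $J$, and then over $l$ by the triangle inequality.
\end{proof}

\section*{Proofs of the Two Orthogonality Lemmas}

Both Lemmas involve a supremum over the lines through a point. Let $x=x_J+r\sigma$ with
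$0\le\sigma\le1$. Let $\partial$ be the derivative on $\PP$ in the direction $\frac12(\cdot-x)^2$, which
changes $P''$ and fixes $j_xP$. If $K$ is of type $\lambda$, then \eqref{e.phase} shows that
\begin{equation}\label{e.deriv}
\partial\,T_K^{\theta,J}g=\frac\lambda\theta\,T_{K'}^{\theta,J}g,
\end{equation}
where $K'$ is of type $\lambda$ and depends only on $K$ and $\sigma$. Suppose that
$\partial f=\lambda\theta^{-1}f'$ with $f,f'\in L^6(\PP)$. Integrating the derivative of $|f|^6$ along each
fiber of $j_x$ gives
\begin{equation}\label{e.sup}
\int_{\R^2}\sup_{P:\,j_xP=q}|f(P)|^6\,dq\lesssim\frac\lambda{|\theta|}\bigl(\|f\|_6^6+\|f'\|_6^6\bigr).
\end{equation}

\begin{proof}[Proof of Lemma~\ref{l.angles}]
Fix $\sigma\in[0,1)$ and take $x=x_J+r\sigma$ in each $J$. By \eqref{e.deriv}, \eqref{e.sup} and
Lemma~\ref{l.six},
\[
\sum_J\sum_\theta\int\sup_{P:\,j_xP=q}|T_\lambda^{\theta,J}g(P)|^6\,dq\lesssim\lambda^{-1+\varepsilon}\|g\|_1.
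\]
Sum over $\lambda\ge1$ by the triangle inequality, and integrate in $\sigma$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l.lengths}]
By \eqref{e.low} with $x=0$, the term $\lambda=0$ is at most a constant times
$\sum_I\beta_{\theta,|I|}*g_I$. Pairing this function with $f\ge0$ gives at most $C\int G\,\MS f$. So its
$L^6$ norm is $\lesssim\|G\|_6\le\|G\|_1^{1/6}$.

Let $\lambda\ge1$. For each $I$ let $f_I=T^{\theta,I}_{K}g_I$, where $K$ is of type $\lambda$ and may depend
on $I$. We claim that
\begin{equation}\label{e.claim}
\Bigl\|\sum_If_I\Bigr\|_6^6\lesssim\lambda^{-6/5+\varepsilon}|\theta|\,\|G\|_1.
\end{equation}
By \eqref{e.deriv} and \eqref{e.sup} with $x=0$, the supremum costs a factor $\lambda/|\theta|$. This leaves
$\lambda^{-1/5+\varepsilon}$, and the sum over $\lambda$ converges. So the claim proves the Lemma.

There is one interval $I\ni0$ of each length, and $f_I$ has frequencies
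$|\zeta|\simeq\lambda/(|\theta||I|^2)$. The Littlewood--Paley inequality in the variable $P(0)$, followed by
H\"older's inequality, gives
\[
\Bigl\|\sum_If_I\Bigr\|_6^6\lesssim\int\Bigl(\sum_I|f_I|^2\Bigr)^3
\le\Bigl(\int\Bigl(\sum_I|f_I|\Bigr)^6\Bigr)^{2/5}\Bigl(\sum_I\int|f_I|^6\Bigr)^{3/5}.
\]
By Lemma~\ref{l.six}, $\sum_I\int|f_I|^6\lesssim\lambda^{-2+\varepsilon}|\theta|\|G\|_1$.

For the other factor put $K^+=\sum_{\sigma\in\Sigma}K_\sigma^+$, with $K_\sigma^+$ as in \eqref{e.plank}. Let
$p_I=T_{K^+}^{\theta,I}g_I$ and $p=\sum_Ip_I$. Then $|f_I|\lesssim p_I$. So \eqref{e.claim} will follow from
\begin{equation}\label{e.positive}
\|p\|_6^6\lesssim(\log2\lambda)^5|\theta|\,\|G\|_1.
\end{equation}
Let $R_I$ be the rectangle of affine polynomials $\Delta$ with $|\Delta'(0)|\le|\theta||I|$ and
$|\Delta(0)|\le|\theta||I|^2$. We use three properties of $p_I$.
\begin{enumerate}
\item We have $p_I\lesssim1$ by \eqref{e.infty}. Also $\|p_I\|_1\lesssim|\theta|\|g_I\|_1$, because
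$\|K^+\|_1\lesssim1$.
\item If $|I'|\ge\lambda|I|$ and $\Delta\in R_I$, then $p_{I'}(P+\Delta)\simeq p_{I'}(P)$. Indeed, after
rescaling by the map $S$ of $I'$, the polynomial $\Delta$ has size $O(1/\lambda)$.
\item For all $P$,
\[
\avg_{\Delta\in R_I}p_I(P+\Delta)\lesssim\int g_I(q)\Bigl(1+\frac{|u(q)-P''|}{|\theta|}\Bigr)^{-2}
\beta_{\theta,|I|}(q-j_0P)\,dq.
\]
Indeed, the average of $K_\sigma^+(Q+\cdot)$ over a unit rectangle of affine polynomials is
$\lesssim\lambda^{-1/2}(1+|Q|)^{-12}$.
\end{enumerate}
Put $p_I^*=\sum_{|I'|\ge\lambda|I|}p_{I'}$. By telescoping and (1),
\[
p^6\le6\sum_Ip_I\Bigl(\sum_{|I'|\ge|I|}p_{I'}\Bigr)^5\lesssim(\log2\lambda)^5\,p+\sum_Ip_I\,(p_I^*)^5.
\]
The first term has integral $\lesssim(\log2\lambda)^5|\theta|\|G\|_1$. In the integral of the second, (2)
allows us to replace $p_I$ by its average over $R_I$. Use the coordinates $(a,q)=(P'',j_0P)$. Then (3) and
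H\"older's inequality give
\begin{align*}
\sum_I\int p_I\,(p_I^*)^5&\lesssim\iint G(q)\Bigl(1+\frac{|u(q)-a|}{|\theta|}\Bigr)^{-2}
\MS\bigl(p(a,\cdot)^5\bigr)(q)\,dq\,da\\
&\lesssim\bigl(|\theta|\,\|G\|_1\bigr)^{1/6}\|p\|_6^5.
\end{align*}
The norm $\|p\|_6$ is finite by (1), so this term can be absorbed. This proves \eqref{e.positive}, and
completes the proof of Theorem~\ref{t.model}.
\end{proof}

\backmatter
\end{document}
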